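\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Pin}{\mathrm{Pin}^+}
\newcommand{\En}{\mathrm{En}}
\newcommand{\kk}{\langle k\rangle}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}

\title{For closed 4-manifolds, every finite stabilization distance occurs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Guth constructed exotic disks in the four-ball that need arbitrarily many stabilizations to become isotopic. The older question, which goes back to Wall, is how many copies of $S^2\times S^2$ are needed to make homeomorphic closed 4-manifolds diffeomorphic. We show that for every $n$ there is a closed exotic pair for which the answer is exactly $n$. These manifolds are non-orientable. Among closed oriented 4-manifolds, we find simple homotopy equivalent pairs whose stabilization distance is finite and arbitrarily large. The proofs combine Rokhlin-type invariants with an odd Chern class on the character variety of the fundamental group. The question for homeomorphic oriented manifolds remains open.
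\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Wall \cite{Wal} proved that homeomorphic closed simply connected smooth 4-manifolds become diffeomorphic after enough \emph{stabilizations}, that is, connected sums with $S=S^2\times S^2$. Gompf \cite{Gom} extended this to all oriented 4-manifolds. The non-orientable exotic pairs of Cappell--Shaneson \cite{CS} and Kreck \cite{Kre84}, on the other hand, never become diffeomorphic. The basic quantitative question is whether one stabilization is enough whenever some number is. It is enough for the standard constructions of closed exotic manifolds \cite{BS}.

In other settings one is not enough. Guth \cite{Gut} found exotic disks in $B^4$ that survive any prescribed number of internal stabilizations, and Auckly \cite{Auc} did the same for closed surfaces. Kang \cite{Kan} found exotic contractible 4-manifolds that survive one stabilization, and Hayden--Kang--Mukherjee \cite{HKM} derived exotic spheres, in manifolds with boundary, that survive one external stabilization. For closed 4-manifolds, we know of no exotic pair that has been shown to need a finite number of stabilizations greater than one. We show that every number occurs.

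\begin{theorem}\label{main}
For every $n\ge1$ there are homeomorphic closed smooth 4-manifolds $X$ and $X'$ that become diffeomorphic after $n$ stabilizations, but not after $n-1$.
\end{theorem}

The manifolds in Theorem \ref{main} are non-orientable, and the proof uses this. We do not settle the conjecture, recalled in \cite{Gut}, that one stabilization suffices for homeomorphic closed \emph{oriented} manifolds. Theorem \ref{oriented} below shows that the conjecture fails if ``homeomorphic'' is weakened to ``simple homotopy equivalent''. For simply connected smooth manifolds these two relations coincide \cite{Fre}.

\subsection{Stabilization distance}

Write $d(X,X')$ for the least $j$ such that $X\#jS$ and $X'\#jS$ are diffeomorphic. Finite distances are hard to bound from below. The usual gauge-theoretic invariants vanish after one stabilization, while bordism invariants are unchanged by stabilization. Algebraic obstructions are limited by cancellation theorems, which bound the topological distance when the fundamental group is finite \cite{HKa} or polycyclic-by-finite \cite{CrS}.

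We use a bordism invariant and an algebraic obstruction together. The bordism invariant forces every stable diffeomorphism to act on the fundamental group by a certain exchange. The algebraic obstruction shows that this exchange cannot be realized, even by a homotopy equivalence, until there have been many stabilizations.

\subsection{Expensive symmetries}

A \emph{base} is a closed connected smooth 4-manifold $B$, with $H_1(B)$ an elementary abelian 2-group, together with two elements $a_1,a_2\in\pi_1(B)$. For each $k\ge2$ we construct a closed manifold $B\kk$ by modifying a neighborhood of the loops $a_1,a_2$. The torsion subgroup of $H_1(B\kk)$ is $H_1(B)$.

A character $\chi\colon H_1(B)\to\{\pm1\}$ has \emph{type 1} if $(\chi(a_1),\chi(a_2))=(-1,1)$, and \emph{type 2} if this pair is $(1,-1)$. A homotopy equivalence $B\kk\to B'\kk$ is \emph{exchanging} if it pulls some type 1 character of $H_1(B')$ back to a type 2 character of $H_1(B)$.

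\begin{theorem}\label{tool}
Let $B$ and $B'$ be bases.
\begin{enumerate}
\item[(a)] If there is a diffeomorphism $B\to B'$ taking $(a_1,a_2)$ to $(a_2,a_1)$, then $d(B\kk,B'\kk)\le k$.
\item[(b)] There is a number $h(B)$, independent of $k$, with the following property. If there is an exchanging homotopy equivalence $B\kk\#jS\to B'\kk\#jS$, then $k\le h(B)+2j$.
\end{enumerate}
\end{theorem}

The obstruction in (b) is a version of Metzler's bias invariant of 2-complexes \cite{Met}, which Kreck--Schafer \cite{KS} applied to 4-manifolds. The classical bias is a determinant, and one stabilization can absorb it. Ours is the class of the identity map of $U(k)$ in $K^1(U(k))$, which is not represented by matrices of size less than $k$. Related ideas appear in Lustig's work on Nielsen equivalence and 2-complexes \cite{Lus}, and in Evans's generating sets that remain Nielsen inequivalent after many stabilizations \cite{Eva}.

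We give two further applications.

\begin{theorem}\label{oriented}
For every $n$ there are closed oriented smooth 4-manifolds that are simple homotopy equivalent and stably diffeomorphic, but are not homeomorphic after $n$ stabilizations.
\end{theorem}

\begin{corollary}\label{spheres}
For every $n\ge1$ there are two smooth 2-spheres in a closed non-orientable 4-manifold that are related by an ambient homeomorphism, and that are related by an ambient diffeomorphism after $n$ external stabilizations but not after $n-1$.
\end{corollary}

Galvin--Kasprowski \cite{GK} give topologically equivalent surfaces that no number of stabilizations makes smoothly equivalent. Corollary \ref{spheres} supplies the finite values.

\section{Preliminaries}

We construct $B\kk$ and prove the upper bound in Theorem \ref{tool}.

\subsection{The manifolds $B\kk$}

Let $H\subset B$ be a regular neighborhood of an embedded wedge of two circles representing $a_1$ and $a_2$. Introduce the set of letters
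\[
\cT=\{s,y\}\cup\{\alpha^\sigma_{ij},\beta^\sigma_{ij}:\sigma=1,2,\ 1\le i,j\le k\}.
\]
The \emph{new generators} are the elements of $\cT$, letters $x_i,x_i'$ for $1\le i\le k$, and a letter $m_t$ for each $t\in\cT$. Let $\varphi$ be the involution that fixes $s$ and $y$, exchanges the superscripts $1$ and $2$, and exchanges $x_i$ with $x_i'$, $m_t$ with $m_{\varphi t}$, and $a_1$ with $a_2$.

Define $k\times k$ matrices $P=P^1$ and $Q=P^2$ over the group ring of the free group by
\[
P^\sigma_{ij}=\alpha^\sigma_{ij}-(\alpha^\sigma_{ij})^{-1}+s\big(\beta^\sigma_{ij}-(\beta^\sigma_{ij})^{-1}\big).
\]
Choose even integers $p_t\ge4$ such that $p_t=p_{t'}$ exactly when $t'\in\{t,\varphi t\}$. Put $g_t=a_\sigma$ if $t$ has superscript $\sigma$, put $g_s=g_y=1$, and set
\[
\mu_t=p_t(t-1)+g_t.
\]
For a group ring element $\xi=\sum n_gg$ and a letter $z$, write $z^\xi=\prod gz^{n_g}g^{-1}$. The factors are put in a fixed order, chosen compatibly with $\varphi$. The relations are
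\begin{align}
&[t,y]=1 && (t\in\cT\smallsetminus\{y\}),\tag{R1}\\
&x_j'=\textstyle\prod_i x_i^{P_{ij}},\qquad x_j=\prod_i (x_i')^{Q_{ij}} && (1\le j\le k),\tag{R2}\\
&[x_i,y]=1 && (1\le i\le k),\tag{R3}\\
&m_t^{\mu_t}=1 && (t\in\cT).\tag{R4}
\end{align}

Take the connected sum of $H$ with one copy of $S^1\times S^3$ for each new generator. Give it a $\Pin$ structure that restricts to the bounding spin structure on each new circle. Every relator has exponent sum zero in $a_1$ and in $a_2$, so it is an orientation-preserving loop. It has a unique framing for which the $\Pin$ structure extends over the trace of the surgery. For the same reason, this framing does not depend on the $\Pin$ structure chosen on $H$. Let $H\kk$ be the result of these surgeries.

\begin{defn}
Set $B\kk=(B\smallsetminus \operatorname{int}H)\cup H\kk$. Let $W$ be the cobordism from $B$ to $B\kk$ with a 1-handle for each new generator and a 2-handle for each relator.
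\end{defn}

If $Z$ is simply connected, then $(B\#Z)\kk=B\kk\#Z$. The entries of $P$ and $Q$ have augmentation $0$, and each $\mu_t$ has augmentation $1$. Hence the $x_i$, $x_i'$ and $m_t$ vanish in homology, and
\[
H_1(B\kk)=H_1(B)\oplus\Z^{\cT}.
\]
Killing the new generators defines a retraction $\pi_1(B\kk)=\pi_1(W)\to\pi_1(B)$.

We will use two kinds of tangential structure: $\Pin$ structures, and spin structures on $T\oplus2L$, where $T$ is the tangent bundle and $L$ is a real line bundle. A structure of either kind on $B$ extends over $W$, if $L$ is extended using the retraction. Indeed, on the part of $W$ lying over $H$ the class $w_2$ vanishes, $L$ is pulled back from a graph, and restriction to $H^1(H;\Z/2)$ is onto.

Every such structure on $B\kk$ also extends over $W$. This holds because $W$ is obtained from $B\kk$ by attaching 3- and 4-handles, so restriction to $B\kk$ is bijective on $H^1(-;\Z/2)$ and injective on $H^2(-;\Z/2)$.

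\subsection{An upper bound for the stabilization distance}

\begin{proof}[Proof of Theorem \ref{tool}(a)]
Define $B\kk^\varphi$ in the same way as $B\kk$, with (R3) replaced by the relations $[x_i',y]=1$. By (R1) and (R2), either of these two families of relations implies the other. Perform both families of surgeries. The $k$ extra loops are null-homotopic, and their framings are compatible with the $\Pin$ structure. Therefore
\[
B\kk\#kS\cong B\kk^\varphi\#kS.
\]

Homotopic graphs in a 4-manifold are isotopic. So we may assume that the given diffeomorphism $B\to B'$ takes $H$ to the corresponding neighborhood in $B'$ and exchanges its two handles. Extend it over the summands $S^1\times S^3$ so that it induces $\varphi$, using a reflection of $S^3$ if it reverses the local orientation. The extension takes the framed relators of $B\kk^\varphi$ to those of $B'\kk$, up to isotopy. Hence $B\kk^\varphi\cong B'\kk$.
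\end{proof}

\section{Homotopy-theoretic Background}

\subsection{Twisted chain complexes}

For a finite complex $V$ and a character $\rho\colon H_1(V)\to\C^*$, let $C(V;\rho)$ be the twisted cellular chain complex. Its differentials are obtained by evaluating matrices over $\Z[H_1(V)]$ at $\rho$. On 2-cells they are the Fox derivatives of the attaching words.

A homotopy equivalence $f\colon V\to V'$ induces chain homotopy equivalences $C(V;f^*\rho)\simeq C(V';\rho)$, also obtained by evaluation. For a smooth family of characters over a manifold $\Omega$, we regard all of these as complexes and maps over the ring $C^\infty(\Omega;\C)$.

\subsection{Odd Chern classes}

Fix $k\ge2$. For a smooth map $g\colon U(k)\to GL_m(\C)$, put
\[
\omega(g)=\big[\operatorname{tr}(g^{-1}dg)^{2k-1}\big]\in H^{2k-1}(U(k);\C).
\]
The forms $\operatorname{tr}(g^{-1}dg)^{2i-1}$ represent the primitive generators of $H^*(U(m);\C)$ for $i\le m$, and they are exact for $i>m$. This gives the following standard properties.
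\begin{itemize}
\item The class $\omega$ is a homotopy invariant. It is additive on products, and on the diagonal blocks of a block triangular matrix.
\item It vanishes if $m<k$. In particular it vanishes on scalar matrices.
\item It is nonzero on the inclusion $U(k)\subset GL_k(\C)$.
\end{itemize}

\begin{lemma}\label{sum}
Let $\Omega$ be a contractible manifold containing a copy of $U(k)$. Let $\Phi$ be a chain homotopy equivalence between finite complexes of trivial bundles over $\Omega$. Suppose that the differentials of both complexes vanish along $U(k)$. Then each $\Phi_i$ is invertible along $U(k)$, and
\[
\textstyle\sum_i(-1)^i\,\omega(\Phi_i|_{U(k)})=0.
\]
\end{lemma}

\begin{proof}
Invertibility is immediate. Choose a chain contraction $\Gamma$ of the mapping cone of $\Phi$. The isomorphism $\partial+\Gamma$ from the odd part of the cone to the even part is defined on all of $\Omega$, so its restriction to $U(k)$ has $\omega=0$. Contractions form an affine space, so along $U(k)$ we may deform $\Gamma$ to the contraction given by $\Phi^{-1}$. Then $\partial+\Gamma$ is the block sum of the $\Phi_i$ in one parity and the $\Phi_i^{-1}$ in the other.
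\end{proof}

\subsection{Bordism and stable diffeomorphism}

There is an isomorphism $\eta\colon\Omega_4^{\Pin}\to\Z/16$. It takes the two $\Pin$ structures on $\RP^4$ to $\pm1$, and it takes $K3$ to $8$ \cite{KT}.

Let $\Pi$ be a group with a character $w\colon\Pi\to\Z/2$. Let $\Omega(\Pi)$ be the bordism group of $\Pin$ 4-manifolds with a map to $B\Pi$ that identifies $w$ with $w_1$. We use the following case of Kreck's theorem \cite[Theorem 2]{Kre99}. Suppose that two closed connected manifolds have the same Euler characteristic and the same class in $\Omega(\Pi)$, and that both maps to $B\Pi$ are isomorphisms on $\pi_1$. Then the manifolds become diffeomorphic after finitely many stabilizations, by a diffeomorphism compatible with the maps to $B\Pi$.

\section{Maps induced by homotopy equivalences}

This section proves Theorem \ref{tool}(b). The relations (R4) determine how a homotopy equivalence acts on characters. The relations (R2) and (R3) then obstruct that action.

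\subsection{The action on characters}

For a character $\chi$ of $H_1(B)$, let $\mathbb T_\chi\cong(\C^*)^{\cT}$ be the set of characters of $H_1(B\kk)$ that restrict to $\chi$.

\begin{lemma}\label{markers}
Let $f\colon B\kk\to B'\kk$ be a homotopy equivalence that pulls a type 1 character $\chi'$ back to a type 2 character $\chi$. Then $(f^*\rho)(t)=\rho(\varphi t)$ for all $\rho\in\mathbb T_{\chi'}$ and $t\in\cT$.
\end{lemma}

\begin{proof}
Add the new generators and relations to a presentation of $\pi_1(B)$. Every $\rho\in\mathbb T_\chi$ is nontrivial, so $\dim H_1(B\kk;\rho)$ is a constant minus the rank of the Fox matrix at $\rho$. Since $\rho$ is trivial on the $x_i$, $x_i'$ and $m_t$, this matrix is block diagonal. Its blocks are as follows.
\begin{itemize}
\item The block coming from $\pi_1(B)$ is constant on $\mathbb T_\chi$.
\item The block (R1) involves only the generators in $\cT$. Its rank is $|\cT|-1$ if $\rho(y)\ne1$, and at most $1$ otherwise.
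\item The block (R2), (R3) involves only the $x_i$ and $x_i'$. It has the maximal rank $2k$ if $\rho(y)\ne1$.
\item Each relation in (R4) gives the $1\times1$ block $\rho(\mu_t)$.
\end{itemize}
So the dimension exceeds its minimum exactly on the union of the hypersurface $\{y=1\}$ and the hypersurfaces
\[
\{t=\lambda_t\},\qquad \lambda_t=1-\chi(g_t)/p_t .
\]
The same description holds in $\mathbb T_{\chi'}$, with numbers $\lambda'_t$.

The map $f^*\colon\mathbb T_{\chi'}\to\mathbb T_\chi$ matches up these hypersurfaces, and each coordinate $t$ pulls back to $\pm$ a primitive monomial. The preimage of $\{t=\lambda_t\}$ contains no unitary character, so it is $\{t'=\lambda'_{t'}\}$ for some $t'$. Hence $t$ pulls back to $\pm(t')^{\pm1}$, and $\lambda_t=\pm(\lambda'_{t'})^{\pm1}$. Both numbers are positive, with odd numerator and even denominator, so both signs are $+$. Thus $p_t=p_{t'}$ and $\chi(g_t)=\chi'(g_{t'})$. Since $\chi$ and $\chi'$ have opposite types, $t'=\varphi t$.
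\end{proof}

\subsection{Computing the chain complex}

Let $\Omega$ be the set of triples $(P,Q,\zeta)$ such that $\zeta\in(-\varepsilon,\varepsilon)$ and $P,Q$ are complex $k\times k$ matrices whose entries have real and imaginary parts in $(-2,2)$. Here $\varepsilon>0$ is small. This set is convex, and it contains
\[
U(k)=\{(P,P^{-1},0):P\text{ unitary}\}.
\]

For each $\chi$ we define a smooth family $\rho(\chi;P,Q,\zeta)\in\mathbb T_\chi$ of unitary characters. Send $s$ to $\mathbf i=\sqrt{-1}$ and $y$ to $e^{\mathbf i\zeta}$. If $\alpha^\sigma_{ij}$ and $\beta^\sigma_{ij}$ are sent to $e^{\mathbf i\theta}$ and $e^{\mathbf i\vartheta}$, then $P^\sigma_{ij}$ evaluates to $2\mathbf i\sin\theta-2\sin\vartheta$. Choose $\theta,\vartheta\in(-\pi/2,\pi/2)$ so that the matrices of Section 2 evaluate to the given complex matrices $P$ and $Q$.

For a matrix-valued function $A$ on $\Omega$, let $\cD(A)$ be the complex
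\[
G^*\longrightarrow R\oplus Y\oplus R^*\oplus Y^*\longrightarrow G
\]
in degrees $3,2,1$. Each summand is a copy of $\C^k$. The differential maps $R$ and $Y$ to $G$ by $A$ and $(1-e^{\mathbf i\zeta})I$, respectively. It maps $G^*$ to $R^*$ and $Y^*$ by the adjoints of these two matrices. Its other components are zero.

Let $B_1$ be obtained from $B$ by using only the generators $s,y$ and the relation $[s,y]=1$. It does not depend on $k$. Define
\[
h(B)=\max_\chi\ \dim H_*(B_1;\ \chi,\ s=\mathbf i,\ y=1).
\]
Then $h(B\#Z)=h(B)+b_2(Z)$ for closed simply connected $Z$.

\begin{prop}\label{split}
For the family $\rho(\chi;P,Q,\zeta)$ there is a chain homotopy equivalence
\[
C(B\kk;\rho)\simeq\cD(PQ-I)\oplus J.
\]
The differential $\partial_J$ depends only on $\zeta$ and vanishes at $\zeta=0$. The homology of $J$ with respect to the differential $\partial_J'(0)$ has total dimension at most $h(B)$.
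\end{prop}

\begin{proof}
Let $W_1$ be the cobordism from $B_1$ to $V=B\kk$ formed by the remaining handles. The complex $D=C(W_1,B_1)$ lies in degrees $1$ and $2$. By the block decomposition in Lemma \ref{markers}, it splits as $D_t\oplus D_x\oplus D_m$, where the summands are as follows.
\begin{itemize}
\item $D_t$ comes from the remaining relations (R1). Its differential is $(1-e^{\mathbf i\zeta})I$.
\item $D_x$ comes from (R2) and (R3). Cancel the $x_j'$ against the first half of (R2). What remains is $R\oplus Y\to G$, with matrices $PQ-I$ and $(1-e^{\mathbf i\zeta})I$.
\item $D_m$ comes from (R4). It is contractible, because $\mu_t$ does not vanish at any unitary character.
\end{itemize}

We claim that the connecting map from $D$ to $C(B_1)$ is null-homotopic. It is zero on $D_x$ and $D_m$, since $\rho$ is trivial on the $x_i$, $x_i'$ and $m_t$. On $D_t$ it factors through the chain complex of the torus spanned by $s$ and $y$. That complex is contractible, because $\rho(s)-1$ is invertible. This proves the claim, and so $C(W_1)\simeq C(B_1)\oplus D$. The same argument applies to the family $\bar\rho w_1$.

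By Poincar\'e--Lefschetz duality, $C(W_1,V;\rho)$ is the dual of $C(W_1,B_1;\bar\rho w_1)$, placed in degrees $3$ and $4$. The character $w_1$ is trivial on the new generators. So, after discarding the contractible part, this complex is the adjoint of $D_t\oplus D_x$.

The map $C(W_1)\to C(W_1,V)$ is null-homotopic. On $C(B_1)$ it is dual to the connecting map for $\bar\rho w_1$, and on $D$ it vanishes for degree reasons. Hence
\[
C(V)\simeq C(B_1)\oplus D_t\oplus D_t^*\oplus D_x\oplus D_x^*,
\]
where the starred complexes are the adjoints, in degrees $3$ and $2$. The last two summands form $\cD(PQ-I)$.

The complex $C(B_1)$ is defined over the principal ideal domain $\C[y^{\pm1}]$, so it is a sum of complexes of rank one and two. For small $\varepsilon$ we may discard the summands that are acyclic at $y=1$. The remaining complex $J_0$ has zero differential at $\zeta=0$, and its rank is at most $h(B)$. Put $J=J_0\oplus D_t\oplus D_t^*$. The last two summands are acyclic for the derivative of the differential at $\zeta=0$, which gives the dimension bound.
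\end{proof}

\subsection{Comparing $PQ$ with $QP$}

\begin{proof}[Proof of Theorem \ref{tool}(b)]
Absorb the stabilizations into $B$ and $B'$. It then suffices to show that $k\le h(B)$ when $j=0$.

By Lemma \ref{markers}, an exchanging equivalence pulls $\rho(\chi';P,Q,\zeta)$ back to $\rho(\chi;Q,P,\zeta)$. Proposition \ref{split} therefore gives a chain homotopy equivalence over $\Omega$,
\[
\Phi\colon\cD(PQ-I)\oplus J'\longrightarrow\cD(QP-I)\oplus J.
\]
All differentials vanish along $U(k)$. Differentiate the equation $\partial\Phi=\Phi\partial$ at a point of $U(k)$, in any direction tangent to $\Omega$. We find that $\Phi$, at that point, intertwines the derivatives of the two differentials. We apply this to two kinds of direction.

\emph{The direction $\zeta$.} The derivative is a differential $\delta$ given by constant matrices. It maps $Y$ isomorphically to $G$, and $G^*$ isomorphically to $Y^*$. The $\delta$-homology of the target of $\Phi$ is thus
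\[
R\oplus R^*\oplus E,
\]
where $R$ and $R^*$ lie in degree $2$, and $E$ is the $\delta$-homology of $J$. The source has the same description, with $J'$ in place of $J$.

Choose constant bases adapted to the $\delta$-boundaries and $\delta$-cycles. Then $\Phi$ is block triangular, and each block on boundaries also appears in the next degree. These blocks cancel in the alternating sum of Lemma \ref{sum}. Hence the maps $\bar\Phi_i$ induced on $\delta$-homology satisfy
\begin{equation}\label{alt}
\textstyle\sum_i(-1)^i\omega(\bar\Phi_i)=0.
\end{equation}

\emph{The directions $Q$.} Given a matrix $\Theta$, move $Q$ with velocity $P^{-1}\Theta$. The derivative of $PQ$ is $\Theta$, and the derivative of $QP$ is $P^{-1}\Theta P$. So in the source, the derivative $\delta_\Theta$ of the differential is $\Theta\colon R\to G$ together with $\Theta^*\colon G^*\to R^*$. In the target, since $P$ is unitary, these two maps are replaced by $P^{-1}\Theta P$ and $P^{-1}\Theta^*P$. On $J$ and $J'$ the derivative is zero.

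First take $\Theta=I$. The map $\Phi$ preserves the image $G\oplus R^*$ of $\delta_I$. It also preserves the kernel of $\delta_I$, and the quotient by this kernel is $R\oplus G^*$. Moreover, $\Phi$ induces the same matrix $M$ on $G$ and on $R$, and the same matrix $M'$ on $R^*$ and on $G^*$. For general $\Theta$ we then obtain
\[
M\Theta=P^{-1}\Theta PM,\qquad M'\Theta^*=P^{-1}\Theta^*PM'.
\]
So $PM$ and $PM'$ commute with all matrices. Thus $M$ and $M'$ are scalar multiples of $P^{-1}$, and
\[
\omega(M)=\omega(M')=-\omega(P)\ne0.
\]

The image and kernel of $\delta_I$ induce a filtration
\[
R^*\subset R^*\oplus E_2\subset R^*\oplus E_2\oplus R
\]
of the $\delta$-homology in degree $2$, and $\bar\Phi_2$ respects it. Let $\Psi_i$ be the map that $\Phi$ induces on the subquotient $E_i$. Then \eqref{alt} becomes
\[
\textstyle\sum_i(-1)^i\omega(\Psi_i)=2\,\omega(P)\ne0.
\]
Some $\Psi_i$ therefore has size at least $k$. Hence $k\le\dim E\le h(B)$.
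\end{proof}

\section{Exotic manifolds with large stabilization distance}

\subsection{The base}

Take the connected sum of nine copies of $\RP^4$, and call the generators of their fundamental groups
\[
c,\ c_2,\ c_3,\ c_4,\ v,\ a_1,\ b_1,\ a_2,\ b_2.
\]
Choose the $\Pin$ structure with $\eta=-1$ on the last summand and $\eta=+1$ on the others. Perform surgery, compatibly with this structure, on the orientation-preserving loops
\[
c^{-1}c_2,\quad c^{-1}c_3,\quad c^{-1}c_4,\quad cva_1b_1,\quad cva_2b_2 .
\]
Call the result $N$. It is a base, with $H_1(N)=(\Z/2)^4$.

A $\Pin$ structure $p$ on $N$ extends over the trace of the surgeries. It is determined by the signs $\epsilon_g=\pm1$ given by $\eta$ on the summands. Changing $p$ by $u\in H^1(N;\Z/2)$ multiplies $\epsilon_g$ by $(-1)^{u(g)}$. So the four summands $c,c_2,c_3,c_4$ always have the same sign, and the possible sign vectors are exactly those with
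\[
\epsilon_c\epsilon_v\epsilon_{a_1}\epsilon_{b_1}=1,\qquad
\epsilon_c\epsilon_v\epsilon_{a_2}\epsilon_{b_2}=-1.
\]
We have
\[
\eta(N,p)=4\epsilon_c+\epsilon_v+\epsilon_{a_1}+\epsilon_{b_1}+\epsilon_{a_2}+\epsilon_{b_2}.
\]

Exactly one of the sums $\epsilon_{a_\sigma}+\epsilon_{b_\sigma}$ is nonzero. It is the sum with $\sigma=1$ precisely when $\epsilon_c=\epsilon_v$. The eight numbers $\pm4\pm1\pm2$ are distinct modulo $16$. Let $u_\sigma\in H^1(N;\Z/2)$ be nonzero on $a_\sigma$ and $b_\sigma$, and zero on the other generators. We conclude:
\begin{equation}\label{levels}
\begin{aligned}
&\text{exactly two structures have $\eta=7$, and they differ by $u_2$;}\\
&\text{exactly two structures have $\eta=15$, and they differ by $u_1$.}
\end{aligned}
\end{equation}

\begin{lemma}\label{stable}
For some $r$ there is a diffeomorphism
\[
N\#K3\#rS\to N\#(11+r)S
\]
taking $(a_1,a_2)$ to $(a_2,a_1)$.
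\end{lemma}

\begin{proof}
The group $\Pi=\pi_1(N)$ has an involution $\psi$ that fixes $c$ and $v$ and exchanges $(a_1,b_1)$ with $(a_2,b_2)$. It preserves the orientation character.

Each generator $g$ defines a homomorphism $\Z/16=\Omega(\langle g\rangle)\to\Omega(\Pi)$. Let $R_g$ be the image of $1$. Then $8R_g=[K3]$, and this class has order at most two. The trace of the surgeries shows that
\[
[N,p]=4\epsilon_cR_c+\epsilon_vR_v+\textstyle\sum_{\sigma}(\epsilon_{a_\sigma}R_{a_\sigma}+\epsilon_{b_\sigma}R_{b_\sigma}).
\]

List the signs in the order $c,v,a_1,b_1,a_2,b_2$, and take
\[
p=(+,+,+,+,+,-),\qquad p'=(-,+,+,-,+,+).
\]
Both vectors satisfy the constraints above, and
\[
\psi_*[N,p']=[N,p]-8R_c=[N,p]+[K3].
\]
Since $N\#K3$ and $N\#11S$ have the same Euler characteristic, Kreck's theorem gives a stable diffeomorphism inducing $\psi$.
\end{proof}

\subsection{Stabilization distance bounds}

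Put
\[
X_k=N\kk\#K3,\qquad X_k'=N\kk\#11S.
\]
These manifolds are homeomorphic, by the following argument of Kreck \cite{Kre84}. By Freedman's classification \cite{Fre}, $K3$ is homeomorphic to $(-E_8)\#(-E_8)\#3S$. Sliding one summand $-E_8$ around an orientation-reversing loop turns it into $E_8$. Finally, $E_8\#(-E_8)$ is homeomorphic to $8S$.

\begin{lemma}\label{forced}
Every diffeomorphism $f\colon X_k\#jS\to X_k'\#jS$ is exchanging.
\end{lemma}

\begin{proof}
Every $\Pin$ structure on either manifold extends over the cobordism $W$, and so restricts to a structure $p$ on $N$. Its invariant is $\eta(N,p)+8$ for $X_k\#jS$, and $\eta(N,p)$ for $X_k'\#jS$.

Extend $u_1$ by zero on $\Z^\cT$. By \eqref{levels}, the target of $f$ has two structures with $\eta=15$ that differ by $u_1$. Their pullbacks restrict to structures on $N$ with $\eta=7$. These two restrictions differ by $f^*u_1|_{H_1(N)}$, which is nonzero because $f$ induces an isomorphism of the torsion subgroups of $H_1$. By \eqref{levels} again, $f^*u_1|_{H_1(N)}=u_2$. The character $(-1)^{u_\sigma}$ has type $\sigma$, so $f$ is exchanging.
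\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Lemma \ref{stable} and Theorem \ref{tool}(a) give an upper bound for $d_k=d(X_k,X_k')$. Lemma \ref{forced} and Theorem \ref{tool}(b) give a lower bound. Together,
\[
\tfrac12\big(k-h(N)-22\big)\le d_k\le k+r.
\]
Choose $k$ with $d_k\ge n$. Then
\[
X=X_k\#(d_k-n)S\quad\text{and}\quad X'=X_k'\#(d_k-n)S
\]
are homeomorphic, and $d(X,X')=n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{spheres}]
We use the standard passage from exotic manifolds to exotic spheres, as in \cite{GK,HKM}. There are diffeomorphisms
\[
K3\#\CP^2\cong4\CP^2\#19\overline{\CP}{}^2,\qquad 11S\#\CP^2\cong12\CP^2\#11\overline{\CP}{}^2,
\]
the first by \cite{MM}. In a connected sum with a non-orientable manifold, $\CP^2$ and $\overline{\CP}{}^2$ are interchangeable. Hence $X\#\CP^2\cong X'\#\CP^2$ for the pair in Theorem \ref{main}.

The projective lines in the two added summands thus give two spheres in a single manifold. The homeomorphism $X\to X'$ extends to a homeomorphism of pairs. Blowing the spheres down shows that they are smoothly equivalent after $j$ external stabilizations exactly when $X\#jS\cong X'\#jS$.
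\end{proof}

\section{Oriented manifolds}

Let $\En$ be the Enriques surface, and let $F=(S^2\times S^2)/(-1,-1)$. Both are oriented and have fundamental group $\Z/2$. Both have $w_2=\ell^2\ne0$, where $\ell$ generates $H^1(-;\Z/2)$. Their signatures are $-8$ and $0$. Put
\[
B=\En\#F,\qquad B'=F\#\En .
\]
In each case, let $a_1$ and $a_2$ generate the fundamental groups of the first and second summands. Comparing such connected sums follows an idea of Teichner \cite{Tei}.

\begin{proof}[Proof of Theorem \ref{oriented}]
Exchanging the summands gives a diffeomorphism $B\to B'$ taking $(a_1,a_2)$ to $(a_2,a_1)$. By Theorem \ref{tool}(a), $d(B\kk,B'\kk)\le k$.

\emph{Simple homotopy equivalence.} There is a topological manifold $*F$ that is homotopy equivalent to $F$ and has nonzero Kirby--Siebenmann invariant \cite{Tei}. Closed oriented 4-manifolds with finite cyclic fundamental group are classified up to homeomorphism by that group, the intersection form, the $w_2$-type and the Kirby--Siebenmann invariant \cite{HKb}. So $\En$ is homeomorphic to $*F\#(-E_8)\#S$. It follows that $B$ and $B'$ are both homotopy equivalent to $F\#F\#(-E_8)\#S$. This gives an orientation-preserving homotopy equivalence $g\colon B\to B'$ with $g_*a_\sigma=a_\sigma$.

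Since $g$ has degree one and is an isomorphism on $\pi_1$, the usual surgery on preimages makes it a diffeomorphism over the neighborhood $H$ of the two loops. Removing $H$ does not change $\pi_1$. By Mayer--Vietoris in the universal covers, $g$ restricts to a homotopy equivalence of the complements of $H$. This equivalence is simple, because $\mathrm{Wh}(\Z/2*\Z/2)=0$ \cite{Sta}. Extending it by the identity of $H\kk$ gives a simple homotopy equivalence $B\kk\to B'\kk$.

\emph{The lower bound.} Let $f\colon B\kk\#jS\to B'\kk\#jS$ be a homeomorphism. It preserves orientation, since the signature is nonzero. Put $\Delta=\langle a_1\rangle*\langle a_2\rangle$, and let $r'\colon\pi_1(B'\kk)\to\Delta$ be the retraction. The elements $r'f_*(a_1)$ and $r'f_*(a_2)$ have order two and have distinct classes in $H_1(\Delta)$. So they are conjugate to $a_1$ and $a_2$, in some order. We show that the order is reversed.

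Let $L$ be the line bundle on the classifying space of $\Delta$ that is nontrivial on both factors. Let $\Omega^L(\Delta)$ be the bordism group of oriented topological 4-manifolds over this space with a spin structure on $T\oplus2L$. Define $\Omega^L(\langle a_\sigma\rangle)$ in the same way. By Mayer--Vietoris, the kernel of
\[
\Omega^L(\langle a_1\rangle)\oplus\Omega^L(\langle a_2\rangle)\longrightarrow\Omega^L(\Delta)
\]
consists of classes of spin manifolds with constant reference map. The invariant
\[
\kappa=\operatorname{sign}+8\operatorname{ks}\in\Z/16
\]
vanishes on topological spin manifolds. So the value of $\kappa$ on the first coordinate is a well-defined function on the image of this map. We have $\kappa(\En)=8$ and $\kappa(F)=0$, for any choice of structures.

Give the target of $f$ the reference map $r'$ and a compatible structure. The cobordism $W$ shows that its class is the image of $(F,\En)$, so its invariant is $0$. Pull the map and the structure back by $f$, and extend them over the corresponding cobordism for the source. If $r'f_*(a_1)$ were conjugate to $a_1$, the same class would be the image of $(\En,F)$, with invariant $8$. This is a contradiction.

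Hence $f_*$ exchanges $a_1$ and $a_2$ in homology, so $f$ is exchanging. Theorem \ref{tool}(b) gives $k\le h(B)+2j$. Any $k>h(B)+2n$ therefore provides the required pair.
\end{proof}

\end{document}
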